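\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathcal G}
\newcommand{\Ld}{\mathcal L}
\newcommand{\diff}{\mathrm d}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lie}{Lie}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The Calabi conjecture for symplectic manifolds\\ and for balanced metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $(M,\omega)$ be a closed symplectic manifold of dimension at least four. Each compatible almost complex structure determines a Chern connection in the anticanonical bundle. We prove that every unitary connection arises in this way. Consequently every closed 2-form in $2\pi c_1(M)$ is a Chern--Ricci form, and $M$ carries a compatible metric of constant Hermitian scalar curvature. The proof regards a connection as a value of a moment map for the group of all isometries of the line bundle. A parallel argument shows that on a compact balanced complex manifold, every volume form is, up to scale, that of a balanced metric in any given balanced class.
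\end{abstract}

\section{Introduction}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$, and fix a Hermitian line bundle $L$ with $c_1(L)=c_1(M,\omega)$ in $H^2(M,\Z)$. A compatible almost complex structure $J$ determines a Chern connection in its anticanonical bundle $K_J^{-1}\cong L$. If $F$ is the curvature of this connection, then $\rho_J=iF$ is the \emph{Chern--Ricci form}. The \emph{Hermitian scalar curvature} $s_J$ is defined by $s_J\,\omega^n=2n\,\rho_J\wedge\omega^{n-1}$. For integrable $J$ these are the usual Ricci form and scalar curvature.

Calabi's three existence questions therefore make sense on any symplectic manifold. Can $\rho_J$ be prescribed? Can it be made proportional to $\omega$? Can $s_J$ be made constant? We answer all three.

\begin{theorem}\label{main}
Suppose that $n\geq2$.
\begin{itemize}
\item Let $B$ be a unitary connection in $L$. Arbitrarily $C^0$-close to any compatible almost complex structure there is a smooth compatible $J$ whose Chern connection is isomorphic to $B$. In particular, every closed 2-form representing $2\pi c_1(M)$ equals $\rho_J$ for some compatible $J$.
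\item If $2\pi c_1(M)=\lambda[\omega]$ with $\lambda\in\R$, there is a compatible $J$ with $\rho_J=\lambda\omega$.
\item Every smooth function $s$ with $\int s\,\omega^n=4\pi n\,c_1(M)\cdot[\omega]^{n-1}$ equals $s_J$ for some compatible $J$. In particular, $s_J$ can always be made constant.
\end{itemize}
\end{theorem}

The proof occupies \S\ref{symplectic}. Interest in these questions goes back to Donaldson's discovery \cite{D1} that $s_J$ is a moment map for the Hamiltonian group; see \cite{AD,Le}. To the best of our knowledge, non-integrable solutions were previously known only in special situations. These include locally homogeneous spaces \cite{dBT,DV,Vz}, manifolds with a large torus action or deformations of existing solutions \cite{Le}, and smoothings of certain K\"ahler orbifolds \cite{Ve}. The known obstructions \cite{KL,Le} concern structures invariant under a Hamiltonian group action. Our solutions have no continuous symmetries.

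In \cite{Fi}, Fine replaces the Hamiltonian group by the group $\G$ of all isometries of $L$, covering arbitrary diffeomorphisms, and finds a moment map whose value records a whole connection. In \S\ref{moment} we see that the Chern connection is a moment map for $\G$ of exactly this form. Its derivative is thus adjoint to an infinitesimal action, and is surjective when certain infinitesimal symmetries are absent. In \S\ref{corrugations} we move the moment map by a prescribed amount, up to a small error, using a rapid oscillation of $J$. In \S\ref{symmetries} we show that such an oscillation can only remove symmetries, in a uniform sense. This allows us to correct the error in \S\ref{exact}.

In \S\ref{balanced} we keep $J$ fixed and integrable, and weaken the condition $\diff\omega=0$ instead. A Hermitian metric $\omega$ is \emph{balanced} if $\diff\omega^{n-1}=0$.

\begin{theorem}\label{main2}
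Let $\omega_0$ be a balanced metric on a compact complex manifold of complex dimension $n\geq3$, and let $\sigma$ be a smooth volume form with $0<\sigma<\omega_0^n$. Then there is a smooth balanced metric $\omega$ such that $\omega^n=\sigma$ and $\omega^{n-1}-\omega_0^{n-1}$ is $\ddb$-exact.
\end{theorem}

Any volume form satisfies the hypothesis after scaling. So every representative of $2\pi c_1^{BC}$ is the Chern--Ricci form of a metric in the given balanced class, and there is a Chern--Ricci flat one when $c_1^{BC}=0$. This problem originates with Fu--Wang--Wu \cite{FWW} and is stated as a conjecture in \cite[\S4]{To}. It was known when the manifold also carries a K\"ahler metric \cite{TW} or an astheno-K\"ahler metric \cite{STW}, and there are examples obtained by gluing \cite{GS}.

Each of \S\ref{symplectic} and \S\ref{balanced} closes with some related problems which we do not solve.

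\section{Prescribing the Chern connection of a symplectic manifold}\label{symplectic}

Throughout this section $n\geq2$ and $B$ is a fixed unitary connection in $L$. For a real 1-form $a$, we write $B+a$ for the connection $\nabla^B-ia$, so that $iF_{B+a}=iF_B+\diff a$. Functions are integrated against $\vol=\omega^n/n!$.

\subsection{Complex volume forms and the moment map}\label{moment}

Define an indefinite pointwise Hermitian pairing of $L$-valued $n$-forms by
\[
(\alpha,\beta)\,\vol=i^{n^2}\alpha\wedge\bar\beta .
\]
A \emph{unitary coframe} is a list of complex covectors $e^1,\dots,e^n$ with $\omega=i\sum e^j\wedge\bar e^j$. We write $e_j,\bar e_j$ for the dual frame.

\begin{definition}
Let $Z\to M$ be the bundle of all elements $\psi=e^1\wedge\dots\wedge e^n\otimes\ell$, where the $e^j$ form a unitary coframe and $\ell\in L$ has length one.
\end{definition}

A section $\psi$ of $Z$ is the same thing as a compatible $J$ together with a unitary isomorphism $K_J^{-1}\cong L$. It satisfies $(\psi,\psi)=1$. The symplectic group of $T^*_xM$ acts transitively on $Z_x$ with stabiliser $\mathrm{SU}(n)$, and the tangent space to $Z_x$ at $\psi$ is
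\[
V_\psi=i\R\psi\;\oplus\;\Big\{\sum s_{jk}\,\bar e^j\wedge\iota_{e_k}\psi\;:\;s_{jk}=s_{kj}\in\C\Big\}.
\]

The $(0,1)$-part of the Chern connection in $K_J$ is $\bar\partial$ (see \cite{Ga}). Hence the corresponding connection $A_\psi$ in $L$ is the unique unitary connection $A$ for which $\diff_A\psi$ has no component of type $(n,1)$. Write $A_\psi=B+\Phi(\psi)$. Then the $(n,1)$-part of $\diff_B\psi$ is $i\Phi(\psi)^{0,1}\wedge\psi$. Contracting with a real vector $X$ and pairing with $\psi$ gives
\begin{equation}\label{Phi}
\Phi(\psi)(X)=2\im(\iota_X\diff_B\psi,\psi).
\end{equation}
Our task is to solve $\Phi(\psi)=0$.

The identity component of $\G$ acts linearly on $\Omega^n(M,L)$ by pull-back. It preserves $\int(\alpha,\beta)$, which does not depend on $\omega$, and so it preserves the symplectic form $2\im\int(\alpha,\beta)$. Each $\eta\in\Lie(\G)$ acts by a skew-adjoint operator, so there is a moment map
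\begin{equation}\label{mu}
\langle\mu(\psi),\eta\rangle=\im\int(\eta\cdot\psi,\psi),
\qquad
\langle\diff\mu_\psi(v),\eta\rangle=2\im\int(\eta\cdot\psi,v).
\end{equation}
Suppose $\eta$ covers the vector field $X$. Given a unitary connection $A$, the action of $\eta$ has the form $\iota_X\diff_A+\diff_A\iota_X+iA(\eta)$. This defines a real function $A(\eta)$, the vertical part of $\eta$, and $(B+a)(\eta)=B(\eta)+a(X)$. We put $\Ld_X=\iota_X\diff_B+\diff_B\iota_X$.

\begin{proposition}\label{mm}
For every section $\psi$ of $Z$ we have $\langle\mu(\psi),\eta\rangle=\int A_\psi(\eta)$. The derivative $D_\psi\colon\Gamma(V_\psi)\to\Omega^1(M)$ of $\Phi$ satisfies
\begin{equation}\label{adjoint}
\int(D_\psi v)(X)=2\im\int(\Ld_X\psi,v)
\end{equation}
for all vector fields $X$.
\end{proposition}

\begin{proof}
The form $\psi\wedge\overline{\diff_B\psi}$ has degree $2n+1$ and so vanishes. Contracting it with $X$ and using Stokes' theorem gives
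\[
\int_M\diff_B\iota_X\psi\wedge\bar\psi
=(-1)^n\int_M\iota_X\psi\wedge\overline{\diff_B\psi}
=-\int_M\psi\wedge\overline{\iota_X\diff_B\psi}.
\]
Hence $\im\int(\Ld_X\psi,\psi)=\int\Phi(\psi)(X)$, by \eqref{Phi}. Adding $\int B(\eta)$ proves the first claim. The second follows from \eqref{mu}, with $\eta$ the $B$-horizontal lift of $X$.
\end{proof}

\begin{remark}
The right-hand side of the first formula is the expression found in \cite{Fi} for the moment map on the space of connections with symplectic curvature. Spaces of $L$-valued $n$-forms were used by Donaldson \cite{D2} for Fano manifolds. Versions of \eqref{adjoint}, in terms of $J$ and volume-preserving diffeomorphisms, appear in Garc\'ia-Prada--Salamon--Trautwein \cite{GST} and Diez--Ratiu \cite{DR}. What is new here is the determination of the image of $\mu$.
\end{remark}

For a real covector $\tau$, define a real covector $S_\tau(v,w)$ by
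\[
S_\tau(v,w)(X)=2\im\big(\iota_X(\tau\wedge v),w\big).
\]
By \eqref{Phi}, the principal symbol of $D_\psi$ is $v\mapsto S_\tau(v,\psi)$.

\begin{lemma}\label{symbol}
For $\tau\neq0$, the map $S_\tau(\,\cdot\,,\psi)\colon V_\psi\to T^*M$ is surjective.
\end{lemma}

\begin{proof}
Choose the coframe so that $\tau=c(e^1+\bar e^1)$ with $c>0$. For $v=\sum s_{jk}\bar e^j\wedge\iota_{e_k}\psi$, the $(n,1)$-part of $\tau\wedge v$ is $-c\sum_j s_{j1}\bar e^j\wedge\psi$. So $S_\tau(v,\psi)=-2c\im\sum_js_{j1}\bar e^j$, and the $s_{j1}$ are arbitrary.
\end{proof}

To write down the adjoint, fix a background Riemannian metric. It gives a real inner product $\langle\,,\rangle$ on $L$-valued $n$-forms, and identifies vectors with covectors. Define a bundle map $Q$ by $\langle Q\alpha,\beta\rangle=2\im(\alpha,\beta)$, and let $\pi_\psi$ be orthogonal projection onto $V_\psi$. Then \eqref{adjoint} says that
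\begin{equation}\label{Dstar}
D_\psi^*X=\pi_\psi Q\,\Ld_X\psi .
\end{equation}
By Lemma~\ref{symbol} this operator has injective symbol. Hence $D_\psi D_\psi^*$ is elliptic, $\ker D^*_\psi$ is a finite-dimensional space of smooth vector fields, and
\begin{equation}\label{elliptic}
\|X\|_{H^1}\leq C\big(\|D^*_\psi X\|+\|X\|\big).
\end{equation}
Here and below, an unlabelled norm of a section is its $L^2$-norm.

\begin{definition}
A section $\psi$ of $Z$ is \emph{regular} if $\ker D^*_\psi=0$.
\end{definition}

This does not depend on the background metric. When $\psi$ is regular, $D_\psi D_\psi^*$ is invertible, and so $D_\psi$ maps smooth sections onto $\Omega^1(M)$. If $X$ preserves both $\omega$ and $J$, then $\Ld_X\psi$ is an imaginary multiple of $\psi$ and $D_\psi^*X=0$. Thus regular sections have no infinitesimal symmetries.

\subsection{Corrugations}\label{corrugations}

We will change $\Phi$ by one term of the form $f^2\diff t$ at a time. The oscillation which does this is modelled on Nash's twist \cite{Na} and on the Narasimhan--Ramanan construction of universal connections \cite{NR}.

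\begin{definition}
A \emph{wave} is a pair $(f,t)$ as follows. The function $f\in C^\infty(M,\R)$ is positive on an open coordinate ball $U$ and zero elsewhere. The real function $t$ is defined and smooth on a larger ball containing $\overline U$, where $\diff t$ is nowhere zero.
\end{definition}

\begin{lemma}\label{waves}
Every real 1-form $a$ is a finite sum $\sum f_j^2\,\diff t_j$, where each $(f_j,t_j)$ is a wave.
\end{lemma}

\begin{proof}
Cover $M$ by finitely many small coordinate balls. Choose smooth functions $\chi\geq0$, each positive exactly on one of the balls, whose squares sum to 1. On a given ball write $a=\sum a_k\diff x_k$. For a large constant $C$,
\[
\chi^2a=\sum_k\big(\chi\sqrt{C+a_k}\big)^2\diff x_k+\sum_k\big(\chi\sqrt C\big)^2\diff(-x_k).\qedhere
\]
\end{proof}

Fix a section $\psi$ and a wave $(f,t)$. Near $\overline U$, write $\psi=e^1\wedge\dots\wedge e^n\otimes\ell$ using a unitary coframe with $\diff t=c(e^1+\bar e^1)$, $c>0$. Put
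\[
p=e^1\wedge\dots\wedge e^{n-1}\wedge\bar e^n\otimes\ell .
\]
Then $p\in V_\psi$, $(p,\psi)=0$ and $(p,p)=-1$. Since $n\geq2$, the form $p$ is divisible by $e^1$, and $\diff t(\bar e_n)=0$. We abbreviate $S=S_{\diff t}$.

A \emph{profile} is a smooth map $\Psi(x,\theta,h)\in Z_x$, defined for $x\in M$, $\theta\in\R/2\pi\Z$ and $h$ near $0$, which is independent of $\theta$ when $x\notin U$. For functions of $(x,\theta,h)$, the symbol $O(h^k)$ means $h^k$ times a smooth function. For $h>0$, a profile gives a section
\[
\psi_h(x)=\Psi\big(x,t(x)/h^2,h\big).
\]
By the chain rule, $\Phi(\psi_h)$ is obtained by substituting $\theta=t/h^2$ into
\[
\widehat\Phi(\Psi)=\Phi(\Psi)+h^{-2}S(\partial_\theta\Psi,\Psi).
\]
In the first term, $\Phi$ is applied with $\theta$ and $h$ held fixed.

\begin{definition}
A profile is a \emph{corrugation} of $\psi$ if
\begin{equation}\label{corr}
\begin{gathered}
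\Psi=\psi+O(h),\qquad \partial_\theta\Psi=-ihfe^{-i\theta}p+O(h^2),\\
h^{-2}S(\partial_\theta\Psi,\Psi)=f^2\diff t+O(h).
\end{gathered}
\end{equation}
It has \emph{order} $k$ if $\widehat\Phi(\Psi)=\Phi(\psi)+f^2\diff t+O(h^k)$.
\end{definition}

\begin{proposition}\label{allorders}
Every $\psi$ has a corrugation. If $\psi$ is regular, it has corrugations of every order.
\end{proposition}

\begin{proof}
Set
\[
\Psi=\sqrt{1+h^2f^2}\;\psi+hfe^{-i\theta}p .
\]
This lies in $Z$, because replacing $e^n$ by $\sqrt{1+|z|^2}\,e^n+z\bar e^n$ does not change $e^n\wedge\bar e^n$. The first two conditions in \eqref{corr} are clear. For the third, note that $\Psi$ and $\partial_\theta\Psi$ are both divisible by $e^1$. Therefore
\[
\big(\iota_X(\diff t\wedge\partial_\theta\Psi),\Psi\big)
=c\,\bar e^1(X)\,(\partial_\theta\Psi,\Psi)=ih^2f^2c\,\bar e^1(X).
\]
Taking twice the imaginary part gives $S(\partial_\theta\Psi,\Psi)=h^2f^2\diff t$. So $\Psi$ is a corrugation, and it has order 1.

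Now let $\psi$ be regular and let $\Psi$ be a corrugation of order $k\geq1$. Write
\[
\widehat\Phi(\Psi)=\Phi(\psi)+f^2\diff t+h^k\big(E_0(x)+E_1(x,\theta)\big)+O(h^{k+1}),
\]
where $E_1$ has mean zero in $\theta$. It vanishes for $x\notin U$. We remove $E_1$ and $E_0$ in turn.

By Lemma~\ref{symbol} and integration in $\theta$, there is a smooth $w(x,\theta)\in V_\psi$, zero for $x\notin U$, with $S(\partial_\theta w,\psi)=-E_1$. Choose $\zeta(x,\theta)\in\mathfrak{sp}(T^*_xM)$, also zero for $x\notin U$, with $\zeta\psi=w$. Replace $\Psi$ by
\[
\exp(h^{k+2}\zeta)\Psi=\Psi+h^{k+2}w+O(h^{k+3}).
\]
Since $\partial_\theta\Psi=O(h)$, this changes $\widehat\Phi$ by $-h^kE_1+O(h^{k+1})$. It preserves \eqref{corr}.

By regularity there is a smooth section $v$ of $V_\psi$ with $D_\psi v=-E_0$. The stabiliser $\mathrm{SU}(n)$ of $\psi$ acts transitively on rays in $T_x^*M$. So $\mathfrak{sp}(T_x^*M)$ is the sum of $\mathfrak{su}(n)$ and the subalgebra which preserves the line $\R\,\diff t$. Using a partition of unity, we can therefore write $v=\xi\psi$, where $\xi$ is a section of $\mathfrak{sp}(T^*M)$ with $\xi\,\diff t=\kappa\,\diff t$ near $\overline U$ for some function $\kappa$.

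Replace $\Psi$ by $g\Psi$, where $g=\exp(h^k\xi)$. The first term of $\widehat\Phi$ changes by $h^kD_\psi v+O(h^{k+1})$. For the second term, note that $g$ preserves $\vol$ and is independent of $\theta$, so
\[
S\big(\partial_\theta(g\Psi),g\Psi\big)=e^{-h^k\kappa}\,g\,S(\partial_\theta\Psi,\Psi).
\]
The map $e^{-h^k\kappa}g$ on covectors is $1+O(h^k)$ and fixes $\diff t$. By the third condition in \eqref{corr}, the second term of $\widehat\Phi$ therefore changes only by $O(h^{k+1})$. The new profile is a corrugation of order $k+1$.
\end{proof}

\subsection{Corrugations remove symmetries}\label{symmetries}

The sections $\psi_h$ converge uniformly to $\psi$, but their first derivatives have size $h^{-1}$. So $D^*_{\psi_h}$ is far from $D^*_\psi$. The next result rests on the fact that the large part of their difference is almost orthogonal to $D^*_\psi X$.

We use the metric of $\psi$ as background, with the monomials in $e^j,\bar e^j$ taken to have length one. We write $D=D_\psi$ and $D_h=D_{\psi_h}$.

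\begin{proposition}\label{compact}
Let $\psi_h$ come from any corrugation of $\psi$. Suppose that, along a sequence $h\to0$, the vector fields $X_h$ are bounded in $H^1$ and $\|D_h^*X_h\|\to0$. Then a subsequence converges in $H^1$ to some $X\in\ker D^*$ with $\diff t(X)=0$ on $U$.
\end{proposition}

\begin{proof}
We have $\Ld_X\psi_h=\Ld_X\Psi+h^{-2}\diff t(X)\,\partial_\theta\Psi$, evaluated at $\theta=t/h^2$. Also $\pi_{\psi_h}=\pi_\psi+O(h)$, and $Q(zp)=2izp$ for $z\in\C$. So \eqref{Dstar} and \eqref{corr} give
\begin{equation}\label{expansion}
D_h^*X=D^*X+2h^{-1}u\,e^{-it/h^2}p+r_h(X),\qquad u=f\,\diff t(X),
\end{equation}
where
\begin{equation}\label{remainder}
|r_h(X)|\leq C\,\mathbf 1_U\,|\diff t(X)|+Ch\big(|X|+|\nabla X|\big).
\end{equation}

We estimate the $L^2$ inner product of the first two terms in \eqref{expansion}. It equals $4h^{-1}\im I$, where
\[
I=\int e^{it/h^2}\,u\,(\Ld_X\psi,p).
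\]
Expand $\Ld_X\psi$ by the Leibniz rule. Only the $\bar e^n$-component of the Lie derivative of $e^n$ pairs non-trivially with $p$. Thus
\[
(\Ld_X\psi,p)=Yu_1+u_2,
\]
where $Y=\bar e_n$, $u_1=-e^n(X)$, and $u_2$ is linear in $X$ and involves no derivatives of $X$.

Choose a vector field $T$ near $\overline U$ with $Tt=1$. Substitute $e^{it/h^2}=-ih^2\,T(e^{it/h^2})$ in $I$ and integrate by parts. All the resulting terms are bounded by $Ch^2\|X\|^2_{H^1}$, with the possible exception of
\[
ih^2\int e^{it/h^2}\,u\,TYu_1 .
\]
In this term write $TY=YT+[T,Y]$ and integrate $Y$ by parts. Since $Yt=0$, the derivative of the exponential vanishes, and we get the same bound. Hence $|I|\leq Ch^2\|X\|_{H^1}^2$, first for smooth $X$ and then, by density, for all $X\in H^1$. It follows that
\begin{equation}\label{key}
\|D^*X\|^2+4h^{-2}\|f\,\diff t(X)\|^2\leq\|D_h^*X-r_h(X)\|^2+Ch\|X\|_{H^1}^2 .
\end{equation}

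Pass to a subsequence for which $X_h\to X$ in $L^2$. The right-hand side of \eqref{key} is bounded along the sequence. So $f\,\diff t(X)=0$, which means that $\diff t(X)=0$ on $U$. Now \eqref{remainder} shows that $\|r_h(X_h)\|\to0$, and a second use of \eqref{key} gives $\|D^*X_h\|\to0$. By \eqref{elliptic} the subsequence is Cauchy in $H^1$, and its limit satisfies $D^*X=0$.
\end{proof}

\begin{lemma}\label{dense}
Regular sections are $C^0$-dense among sections of $Z$. Moreover, if $\psi$ is regular and $\psi_h$ comes from a corrugation of $\psi$, there is a constant $C$ such that, for all small $h$ and all $X$,
\begin{equation}\label{gap}
\|X\|_{H^1}\leq C\|D_h^*X\| .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $\dim\ker D^*=m>0$. Choose a wave such that $\diff t(X)$ is not identically zero on $U$ for some $X\in\ker D^*$, and take a corrugation. We claim that $\dim\ker D_h^*<m$ for all small $h$.

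If not, then along a sequence $h\to0$ there are $m$ elements of $\ker D_h^*$ which are orthonormal in $H^1$. By Proposition~\ref{compact} they subconverge to $m$ orthonormal elements of a proper subspace of $\ker D^*$, which is impossible. This proves the claim. After at most $m$ such steps, each as small as we like in $C^0$, we reach a regular section.

Finally, if \eqref{gap} failed, there would be a sequence with $\|X_h\|_{H^1}=1$ and $\|D_h^*X_h\|\to0$. Proposition~\ref{compact} would then give a non-zero element of $\ker D^*$.
\end{proof}

\subsection{Exact solutions}\label{exact}

We use the following standard form of the implicit function theorem, both here and in \S\ref{balanced}.

\begin{lemma}\label{ift}
Let $N_h(X)=E_h+\Delta_hX+R_h(X)$ be maps between two Banach spaces, defined for $\|X\|\leq h^a$, where $a>0$. Suppose that $\Delta_h$ is linear and invertible, that $R_h(0)=0$, and that
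\begin{gather*}
\|E_h\|\leq Ch^{3a+2},\qquad\|\Delta_h^{-1}\|\leq Ch^{-a},\\
\|R_h(X)-R_h(X')\|\leq Ch^{-a}\big(\|X\|+\|X'\|\big)\|X-X'\|.
\end{gather*}
Then, for small $h$, the map $N_h$ has a zero with $\|X\|\leq h^{2a+1}$.
\end{lemma}

\begin{proof}
On the ball of radius $h^{2a+1}$, the map $X\mapsto-\Delta_h^{-1}(E_h+R_h(X))$ has Lipschitz constant at most $2C^2h$. It sends $0$ to a point of norm at most $C^2h^{2a+2}$. So for small $h$ it is a contraction of this ball.
\end{proof}

\begin{proposition}\label{step}
Let $\psi$ be regular and let $(f,t)$ be a wave. Arbitrarily $C^0$-close to $\psi$ there is a smooth regular section $\psi'$ with $\Phi(\psi')=\Phi(\psi)+f^2\diff t$.
\end{proposition}

\begin{proof}
Take a corrugation of order $k$, where $k$ will be chosen below. In what follows the constants $C$ may depend on $k$, but the exponent $a$ does not. We have $\|\psi_h\|_{C^m}\leq C_mh^{-2m}$ for every $m$.

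Let $\Pi$ be the fibrewise nearest-point retraction onto $Z$, defined near the image of $\psi$. Consider the map from $C^{2,1/2}$ vector fields to $C^{0,1/2}$ 1-forms given by
\[
N_h(X)=\Phi\big(\Pi(\psi_h+D_h^*X)\big)-\Phi(\psi)-f^2\diff t .
\]
Its constant term satisfies $\|E_h\|_{C^1}\leq Ch^{k-2}$, and its linear term is $\Delta_h=D_hD_h^*$.

The operator $\Delta_h$ is elliptic and self-adjoint. By \eqref{gap} it is invertible, with $\|X\|\leq C\|\Delta_hX\|$. Its principal symbol depends only on the value of $\psi_h$, so it is uniformly elliptic. On a ball of radius $h^2$, rescaled to unit size, the coefficients of $h^4\Delta_h$ are bounded in every $C^m$. The interior Schauder estimate on these balls gives
\[
\|X\|_{C^{2,1/2}}\leq Ch^{-2n-6}\big(\|\Delta_hX\|_{C^{0,1/2}}+\|X\|\big)\leq Ch^{-2n-6}\|\Delta_hX\|_{C^{0,1/2}}.
\]

Next we bound the nonlinear term. Put $v=D_h^*X$, so that $\|v\|_{C^{1,1/2}}\leq Ch^{-6}\|X\|_{C^{2,1/2}}$. Since $v$ is tangent to $Z$,
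\[
\Pi(\psi_h+v)=\psi_h+v+q(\psi_h,v)(v,v)
\]
for a smooth map $q$ which is independent of $h$. By \eqref{Phi}, $\Phi$ is the restriction of a fixed bounded quadratic map $C^{1,1/2}\to C^{0,1/2}$. The product and chain rules now give the estimate for $R_h$ in Lemma~\ref{ift}, with some exponent $a\geq2n+6$ depending only on $n$.

Choose $k\geq3a+4$. For small $h$, Lemma~\ref{ift} gives a zero $X$ of $N_h$. Set $\psi'=\Pi(\psi_h+D_h^*X)$. The bound on $X$ gives $\|\psi'-\psi_h\|_{C^1}\leq Ch^2$, so $\psi'\to\psi$ uniformly. The equation $N_h(X)=0$ is a smooth second-order system whose symbol at the solution is close to that of $DD^*$. It is therefore elliptic, and $X$ and $\psi'$ are smooth.

Finally, $\|\psi_h\|_{C^1}\leq Ch^{-1}$, so \eqref{Dstar} gives $\|D^*_{\psi'}X'-D_h^*X'\|\leq Ch\|X'\|_{H^1}$ for all $X'$. Together with \eqref{gap}, this shows that $\psi'$ is regular.
\end{proof}

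\begin{proof}[Proof of Theorem~\ref{main}]
Lift the given almost complex structure to a section of $Z$. By Lemma~\ref{dense} there is a regular section $\psi$ arbitrarily close to it. Use Lemma~\ref{waves} to write $-\Phi(\psi)=\sum f_j^2\diff t_j$, and apply Proposition~\ref{step} to each wave in turn. After finitely many steps, each arbitrarily small in $C^0$, we obtain a section whose Chern connection is $B$.

Any closed 2-form representing $2\pi c_1(M)$ equals $iF_B$ for some $B$. This proves the first two statements.

For the third, fix a closed 2-form $\rho_0$ representing $2\pi c_1(M)$. The top-degree form $s\,\omega^n-2n\,\rho_0\wedge\omega^{n-1}$ has integral zero, so it is exact. Wedge product with $\omega^{n-1}$ is an isomorphism $\Lambda^1\to\Lambda^{2n-1}$, so this form equals $2n\,\diff b\wedge\omega^{n-1}$ for some 1-form $b$. Now choose $J$ with $\rho_J=\rho_0+\diff b$.
\end{proof}

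\begin{remark}
If $c_1(M)=0$ in $H^2(M,\Z)$, we can take $B$ trivial. So in dimension at least four, every closed symplectic Calabi--Yau manifold has a compatible metric whose Chern connection has holonomy in $\mathrm{SU}(n)$. These are the generalised Calabi--Yau structures of \cite{dBT}.

If instead $c_1(M)=[\omega]$, we can take $B$ with $\frac{i}{2\pi}F_B=\omega$. Then $\mu(\psi)$ lies on the coadjoint orbit which Fine associates to $B$. By equivariance, the image of $\mu$ contains that whole orbit.
\end{remark}

\subsection{Further questions}

It is natural to ask for a version of Theorem~\ref{main} in which $J$ is invariant under a Hamiltonian torus action. The obstructions of \cite{KL,Le} then apply, and the waves must be invariant too. It would be interesting to know how the answer depends on the dimension of the reduced spaces.

We have fixed $\omega$ and varied $J$. Donaldson's Calabi--Yau problem on four-manifolds, studied in \cite{TWY}, fixes $J$ and varies $\omega$. That equation is determined rather than underdetermined, and our argument says nothing about it.

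\section{Prescribing the volume form of a balanced metric}\label{balanced}

In Fine's account of the K\"ahler case, one prescribes the volume form within a single orbit of the group of positive functions, the non-compact part of the complex gauge group. For balanced metrics the potential is an $(n-2,n-2)$-form, on which this group acts by multiplication. One class now contains many orbits, and we use corrugations to find an orbit containing a solution. Throughout this section, $M$, $\omega_0$ and $\sigma$ are as in Theorem~\ref{main2}.

\subsection{Orbits of positive functions}

Every positive $(n-1,n-1)$-form $\Gamma$ equals $\omega^{n-1}/(n-1)!$ for a unique Hermitian metric $\omega$ \cite{Mi}. Put
\[
F(\Gamma)=(n-1)\log(\omega^n/\sigma).
\]
In a unitary coframe for $\omega$, a real $(n-1,n-1)$-form $\Gamma'$ has a Hermitian matrix, defined by $\Gamma'\wedge ie^j\wedge\bar e^k=\Gamma'_{jk}\,\omega^n/n!$. Write $\tr_\Gamma\Gamma'$ for its trace. The matrix of $\Gamma$ itself is the identity. If $\Gamma'$ is positive, diagonalising gives $F(\Gamma')-F(\Gamma)=\log\det(\Gamma'_{jk})$. So the derivative of $F$ at $\Gamma$ is $\tr_\Gamma$. By the inequality of arithmetic and geometric means,
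\begin{equation}\label{amgm}
F(\Gamma)<F(\Gamma')\quad\Longrightarrow\quad\tr_\Gamma(\Gamma-\Gamma')<0 .
\end{equation}

Let $\Gamma_0=\omega_0^{n-1}/(n-1)!$. By hypothesis $F(\Gamma_0)>0$. Put $\Theta_0=\epsilon\,\omega_0^{n-2}$, with $\epsilon>0$ so small that $\Gamma_*=\Gamma_0-\ddb\Theta_0$ is positive and $F(\Gamma_*)>0$. For a real $(n-2,n-2)$-form $\Theta$, write
\[
\Gamma_\Theta=\Gamma_*+\ddb\Theta .
\]

\begin{definition}
The form $\Theta$ is \emph{admissible} if $\Gamma_\Theta$ is positive, and $\Theta\wedge i\alpha\wedge\bar\alpha\wedge i\beta\wedge\bar\beta>0$ for all linearly independent $(1,0)$-covectors $\alpha,\beta$.
\end{definition}

The form $\Theta_0$ is admissible. To prove Theorem~\ref{main2}, it suffices to find an admissible $\Theta$ with $F(\Gamma_\Theta)=0$.

\begin{lemma}\label{max}
Suppose that $\Theta$ is admissible and $F(\Gamma_\Theta)<F(\Gamma_*)$ everywhere. Then the derivative of $F$ along the orbit of $\Theta$,
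\[
P_\Theta\phi=\tr_{\Gamma_\Theta}\ddb(\phi\,\Theta),
\]
is elliptic and invertible. Moreover $P_\Theta1<0$, and $\sup|\phi|\leq\sup|P_\Theta\phi|/\inf|P_\Theta1|$.
\end{lemma}

\begin{proof}
On a covector $\tau\neq0$, the leading coefficient of $P_\Theta$ is a positive multiple of $\omega\wedge i\tau^{1,0}\wedge\tau^{0,1}\wedge\Theta$, where $\omega$ is the metric of $\Gamma_\Theta$. This is positive by admissibility. The zeroth-order coefficient is $P_\Theta1=\tr_{\Gamma_\Theta}(\Gamma_\Theta-\Gamma_*)$, which is negative by \eqref{amgm}. The estimate follows from the maximum principle. Since $P_\Theta$ has index zero, it is invertible.
\end{proof}

\subsection{Lowering the volume form}

The oscillation we use is a local counterpart of the one-variable solutions on tori found in \cite{FWW}.

\begin{proposition}\label{step2}
Let $\Theta$ be admissible, let $(f,t)$ be a wave with $f<1$, and put
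\[
G=F(\Gamma_\Theta)+\log(1-f^2).
\]
Then there are admissible forms $\Theta'$ with $F(\Gamma_{\Theta'})$ arbitrarily $C^0$-close to $G$. If $F(\Gamma_\Theta)<F(\Gamma_*)$ everywhere, there is one with $F(\Gamma_{\Theta'})=G$.
\end{proposition}

\begin{proof}
Let $\omega$ be the metric of $\Gamma_\Theta$. Near $\overline U$, choose a unitary coframe of $(1,0)$-forms with $\partial t=c\,e^1$, $c>0$. Since $n\geq3$, we can define the real $(n-2,n-2)$-form
\[
\gamma(x,\theta)=fc^{-2}\big(e^{i\theta}\,ie^2\wedge\bar e^3+e^{-i\theta}\,ie^3\wedge\bar e^2\big)\wedge\bigwedge_{j\geq4}ie^j\wedge\bar e^j .
\]
Put $\Gamma^\theta=\Gamma_\Theta+i\partial t\wedge\bar\partial t\wedge\gamma$. Its matrix is the identity, apart from entries of modulus $f$ in positions $(2,3)$ and $(3,2)$. So $\Gamma^\theta$ is positive and $F(\Gamma^\theta)=G$ for every $\theta$.

We consider profiles $\Xi(x,\theta,h)$, now with values in real $(n-2,n-2)$-forms, such that
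\begin{equation}\label{corr2}
\Xi=\Theta+O(h),\qquad\partial_\theta\Xi=-h^2\partial_\theta\gamma+O(h^3).
\end{equation}
One example is $\Theta-h^2\gamma$. This time we put $\Theta_h(x)=\Xi(x,t(x)/h,h)$. By the chain rule and the equation $\partial_\theta^2\gamma=-\gamma$,
\[
\diff\Theta_h=\diff\Theta+O(h),\qquad\Gamma_{\Theta_h}=\Gamma^\theta+O(h).
\]
As before, these are identities between smooth functions of $(x,\theta,h)$, into which one substitutes $\theta=t/h$. So $\Theta_h$ is admissible for small $h$, and $F(\Gamma_{\Theta_h})=G+O(h)$. This proves the first claim.

Now assume that $F(\Gamma_\Theta)<F(\Gamma_*)$. Suppose that, for some $k\geq1$,
\[
F(\Gamma_{\Theta_h})=G+h^kE(x,\theta)+O(h^{k+1}).
\]
Multiplying $\Xi$ by $1+h^k\phi(x)$ changes $E$ to $E+P^\theta\phi$, where
\[
P^\theta\phi=\tr_{\Gamma^\theta}\big(\ddb(\phi\,\Theta)+\phi\,(\Gamma^\theta-\Gamma_\Theta)\big).
\]
As in Lemma~\ref{max}, $P^\theta$ has positive leading coefficient, and $P^\theta1=\tr_{\Gamma^\theta}(\Gamma^\theta-\Gamma_*)<0$ by \eqref{amgm}. The average of $P^\theta$ over $\theta$ has the same two properties, so it is invertible. Hence we can choose $\phi$ so that $E'=E+P^\theta\phi$ has mean zero in $\theta$. Then $E'$ vanishes for $x\notin U$.

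Next add $h^{k+2}w(x,\theta)\,\omega^{n-2}/(n-2)!$ to $\Xi$, where $w$ is a real function which vanishes for $x\notin U$. This changes $E'$ by
\[
\partial_\theta^2w\;\tr_{\Gamma^\theta}\frac{i\partial t\wedge\bar\partial t\wedge\omega^{n-2}}{(n-2)!}
=c^2\Big(\frac2{1-f^2}+n-3\Big)\,\partial_\theta^2w .
\]
The coefficient is positive and independent of $\theta$, so we can choose $w$ to cancel $E'$. Both modifications preserve \eqref{corr2}. By induction, for every $k$ there is a profile with $F(\Gamma_{\Theta_h})=G+O(h^k)$.

Finally, consider the map $N_h\colon C^{2,1/2}\to C^{0,1/2}$ given by
\[
N_h(\phi)=F\big(\Gamma_{(1+\phi)\Theta_h}\big)-G .
\]
Its constant term has $C^1$-norm at most $Ch^{k-1}$. Its linear term is $P_{\Theta_h}$. This is uniformly elliptic, and $P_{\Theta_h}1=P^\theta1+O(h)$ is bounded above by a negative constant. Lemma~\ref{max} and Schauder estimates on balls of radius $h$ give $\|P_{\Theta_h}^{-1}\|\leq Ch^{-3}$.

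We also have $\|\Theta_h\|_{C^3}\leq Ch^{-3}$, and $\Gamma_{\Theta_h}$ takes values in a fixed compact set of positive forms. So the nonlinear term satisfies the estimate of Lemma~\ref{ift}, with an exponent $a\geq4$ independent of $k$. Taking $k\geq3a+3$, we obtain a zero $\phi$ of $N_h$. For small $h$, the form $\Theta'=(1+\phi)\Theta_h$ is admissible and the equation is elliptic at $\phi$. Hence $\Theta'$ is smooth.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Every smooth positive function $u$ is a finite sum $-\sum\log(1-f_j^2)$, where the $(f_j,t_j)$ are waves with $f_j<1$. To see this, take the functions $\chi_j$ from the proof of Lemma~\ref{waves} and let $t_j$ be a coordinate. Put $f_j=(1-e^{-\chi_j^2u})^{1/2}$, which is $\chi_j$ times a smooth positive function.

Choose a constant $\delta>0$ smaller than the minima of both $F(\Gamma_0)$ and $F(\Gamma_*)$. Decompose $u=F(\Gamma_0)-\delta$ as above. Starting from $\Theta_0$, apply the first part of Proposition~\ref{step2} to each wave in turn. This gives an admissible $\Theta$ with $F(\Gamma_\Theta)$ so close to $\delta$ that $0<F(\Gamma_\Theta)<F(\Gamma_*)$.

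Now decompose $u=F(\Gamma_\Theta)$, and apply the second part of Proposition~\ref{step2} to each wave in turn. Its hypothesis continues to hold, because $F$ never increases. We end with an admissible $\Theta'$ for which $F(\Gamma_{\Theta'})=0$. The corresponding metric has $\omega^n=\sigma$. It is balanced and lies in the required class, because $\Gamma_{\Theta'}-\Gamma_0=\ddb(\Theta'-\Theta_0)$.
\end{proof}

\begin{remark}
When $\omega_0$ is K\"ahler, we get a complete answer: a volume form $\sigma$ occurs in the balanced class of $\omega_0$ if and only if $\int_M\sigma\leq\int_M\omega_0^n$. Indeed, Yau's theorem \cite{Ya} gives a K\"ahler metric $\omega_1\in[\omega_0]$ with $\omega_1^n=b\sigma$, where $b=\int_M\omega_0^n/\int_M\sigma$. If $b=1$ we use $\omega_1$, and if $b>1$ we apply Theorem~\ref{main2} to $\omega_1$. Conversely, a solution $\omega$ satisfies
\[
b\int_M\sigma=\int_M\omega^{n-1}\wedge\omega_1\geq b^{1/n}\int_M\sigma,
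\]
so $b\geq1$. This last argument is taken from \cite{FWW}.
\end{remark}

\subsection{Further questions}

Our solutions are far from unique. Fu--Wang--Wu proposed looking for a preferred one, with potential of the special form $\phi\,\omega_0^{n-2}$; see \cite{FWW,To}. We have not solved that scalar equation, since we choose the orbit to suit $\sigma$.

One can also fix $\sigma$ and a balanced class, and ask for which constants $b$ the form $b\sigma$ occurs. By Theorem~\ref{main2} these constants form an interval with lower end zero. In a K\"ahler class the upper end is attained by Yau's metric. We do not know when it is attained in general.

{\small
\begin{thebibliography}{FWW}

\bibitem[AD]{AD} V. Apostolov and T. Dr\u aghici. The curvature and the integrability of almost-K\"ahler manifolds: a survey. \emph{Fields Inst. Commun.} 35, 2003.

\bibitem[dBT]{dBT} P. de Bartolomeis and A. Tomassini. On solvable generalized Calabi--Yau manifolds. \emph{Ann. Inst. Fourier} 56, 2006.

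\bibitem[DV]{DV} A. Della Vedova. Special homogeneous almost complex structures on symplectic manifolds. \emph{J. Symplectic Geom.} 17, 2019.

\bibitem[DR]{DR} T. Diez and T. Ratiu. Group-valued momentum maps for actions of automorphism groups. arXiv preprint, 2020.

\bibitem[D1]{D1} S. Donaldson. Remarks on gauge theory, complex geometry and 4-manifold topology. In \emph{Fields Medallists' Lectures}, World Scientific, 1997.

\bibitem[D2]{D2} S. Donaldson. The Ding functional, Berndtsson convexity and moment maps. In \emph{Geometry, Analysis and Probability}, Birkh\"auser, 2017.

\bibitem[Fi]{Fi} J. Fine. The Hamiltonian geometry of the space of unitary connections with symplectic curvature. arXiv preprint, 2011.

\bibitem[FWW]{FWW} J. Fu, Z. Wang and D. Wu. Form-type Calabi--Yau equations. \emph{Math. Res. Lett.} 17, 2010.

\bibitem[GST]{GST} O. Garc\'ia-Prada, D. Salamon and S. Trautwein. Complex structures, moment maps, and the Ricci form. \emph{Asian J. Math.} 24, 2020.

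\bibitem[Ga]{Ga} P. Gauduchon. Hermitian connections and Dirac operators. \emph{Boll. Un. Mat. Ital. B} 11, 1997.

\bibitem[GS]{GS} F. Giusti and C. Spotti. A Kummer construction for Chern--Ricci flat balanced manifolds. \emph{Math. Z.}, 2024.

\bibitem[KL]{KL} J. Keller and M. Lejmi. On the lower bounds of the $L^2$-norm of the Hermitian scalar curvature. \emph{J. Symplectic Geom.} 18, 2020.

\bibitem[Le]{Le} M. Lejmi. Extremal almost-K\"ahler metrics. \emph{Internat. J. Math.} 21, 2010.

\bibitem[Mi]{Mi} M.-L. Michelsohn. On the existence of special metrics in complex geometry. \emph{Acta Math.} 149, 1982.

\bibitem[NR]{NR} M. S. Narasimhan and S. Ramanan. Existence of universal connections. \emph{Amer. J. Math.} 83, 1961.

\bibitem[Na]{Na} J. Nash. $C^1$ isometric imbeddings. \emph{Ann. of Math.} 60, 1954.

\bibitem[STW]{STW} G. Sz\'ekelyhidi, V. Tosatti and B. Weinkove. Gauduchon metrics with prescribed volume form. \emph{Acta Math.} 219, 2017.

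\bibitem[To]{To} V. Tosatti. Non-K\"ahler Calabi--Yau manifolds. \emph{Contemp. Math.} 644, 2015.

\bibitem[TW]{TW} V. Tosatti and B. Weinkove. The Monge--Amp\`ere equation for $(n-1)$-plurisubharmonic functions on a compact K\"ahler manifold. \emph{J. Amer. Math. Soc.} 30, 2017.

\bibitem[TWY]{TWY} V. Tosatti, B. Weinkove and S.-T. Yau. Taming symplectic forms and the Calabi--Yau equation. \emph{Proc. London Math. Soc.} 97, 2008.

\bibitem[Ve]{Ve} C. Vernier. Almost-K\"ahler smoothings of compact complex surfaces with $A_1$ singularities. \emph{J. Symplectic Geom.} 18, 2020.

\bibitem[Vz]{Vz} L. Vezzoni. A note on canonical Ricci forms on 2-step nilmanifolds. \emph{Proc. Amer. Math. Soc.} 141, 2013.

\bibitem[Ya]{Ya} S.-T. Yau. On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I. \emph{Comm. Pure Appl. Math.} 31, 1978.

\end{thebibliography}
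}

\end{document}
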